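\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\St}{\mathsf{St}}
\newcommand{\AN}{\mathsf{A}_n}
\newcommand{\SN}{\mathsf{S}_n}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[A One-Class Waring Theorem]{A One-Class Waring Theorem for Finite Simple Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

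\begin{abstract}
Let $w$ be a nontrivial word. We prove that every sufficiently large finite non-abelian simple group is the square of a single conjugacy class of values of $w$. More generally, any two nontrivial words, which may share variables, take values at a common tuple whose conjugacy classes multiply onto all non-identity elements. This strengthens both the Waring theorem of Larsen, Shalev and Tiep and the asymptotic form of Thompson's conjecture. As an application, Shalev's surjectivity conjecture holds for every cyclically reduced word in which some letter occurs once or twice.
\end{abstract}

\maketitle

\section{Introduction}

A word $w$ in the free group $F_d$ can be evaluated at any $d$-tuple of elements of a group $G$, and we write $w(G)$ for the set of its values. Throughout, a \emph{simple group} is a finite non-abelian simple group.

Two well-known theorems provide such groups with bases of order $2$. The Waring theorem of Larsen, Shalev and Tiep \cite{LS,LST} states that $w_1(G)w_2(G)=G$ for nontrivial words $w_1,w_2$ and all large simple $G$. Thompson's conjecture states that $C^2=G$ for some conjugacy class $C$. Following Ellers and Gordeev \cite{EG} and others, it was proved for all large $G$ by Larsen and Tiep \cite{LT2,LT3}, and for the remaining groups by Liao, Wang and Zhang \cite{LWZ}.

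In answer to a question of Vu, Larsen and Tiep \cite{LT1} showed that most of the basis $w(G)$ is redundant: a subset of size $O(|G|^{1/2}\log^{1/2}|G|)$ is enough. Their subsets are chosen at random and are not invariant under conjugation. Since $w(G)$ is a union of conjugacy classes, one can also ask how many of these classes are needed. We show that one suffices.

\begin{thm}\label{one}
Let $w$ be a nontrivial word. Every sufficiently large simple group $G$ has a conjugacy class $C\subseteq w(G)$ such that $C^2=G$.
\end{thm}

This does not follow from the size of $w(G)$: there are real classes of size $|G|^{1-o(1)}$, and inverse-closed normal sets of positive density, whose square is not $G$, see \cite{Sh}. We deduce Theorem \ref{one} from a statement about several words evaluated at the \emph{same} tuple.

\begin{thm}\label{main}
Let $W$ be a finite set of nontrivial elements of $F_d$. For every sufficiently large simple group $G$ there is a tuple $x\in G^d$ such that the classes $w(x)^G$, $w\in W$, are real and
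$$w(x)^G\cdot w'(x)^G\supseteq G\setminus\{1\}\qquad\text{for all } w,w'\in W.$$
\end{thm}

Taking $W=\{w\}$ gives Theorem \ref{one}. Taking two words gives the theorem of \cite{LST}, with a single pair of classes accounting for all non-identity elements.

Because the words may share variables, we also obtain information about single word maps. Shalev conjectured that a word which is not a proper power is surjective on all alternating groups of large degree and all simple groups of Lie type of large rank, see \cite{BGK}. Some restriction on the groups is necessary in general \cite{JLO}. We do not settle this conjecture, but we prove it, with no condition on the rank, for the following words.

\begin{cor}\label{quadratic}
Let $w$ be a cyclically reduced word which is not a proper power. Suppose that for some letter $z$ the total number of occurrences of $z$ and $z^{-1}$ in $w$ is $1$ or $2$. Then $w(G)=G$ for every sufficiently large simple group $G$.
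\end{cor}

The other letters may occur in any way. Examples are the words $azbz^{-1}$, where $a$ and $b$ are arbitrary nontrivial words not involving $z$.

For alternating groups, Theorem \ref{one} is due to Larsen and Shalev \cite{LS}. For several families of small rank it follows from the results of Guralnick and Malle \cite[\S7]{GM}, who also proved that every simple group has \emph{some} pair of classes whose product contains all non-identity elements. In bounded rank we combine split word values with the Gauss decomposition of Ellers and Gordeev, as Hui, Larsen and Shalev \cite{HLS} did over infinite fields.

The main case is that of classical groups of large rank over small fields, where split regular elements do not exist. There we use the Gauss decomposition only to pass to a Levi subgroup $\SL_m$. We then cut an element of $\SL_m$ into two diagonal blocks, each of which is semisimple or a scalar multiple of a pseudo-reflection. Such blocks are factored by arguments of Gow and of Levelt. The proof of Theorem \ref{main} uses neither the theorem of \cite{LST} nor Thompson's conjecture for groups of Lie type, and for classical groups it needs no character estimates. We end by showing that in large rank the thin bases of \cite{LT1} can be found inside one class, see Proposition \ref{thin}.

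\section{Word Values in Special Linear Groups}

We fix $W\subset F_d$ as in Theorem \ref{main}. Implied constants, and the meaning of ``sufficiently large'', may depend on $W$.

\begin{lem}\label{sl2}
There are constants $\kappa,D>0$ with the following property. For every sufficiently large prime power $Q$ there are a set $X_Q$ with $|X_Q|\ge\kappa Q$, tuples $x(t)\in\SL_2(Q)^d$ for $t\in X_Q$, and maps $\alpha_w\colon X_Q\to\FF_Q^\times$ for $w\in W$, with fibres of size at most $D$, such that $w(x(t))$ is conjugate in $\SL_2(Q)$ to $\diag(\alpha_w(t),\alpha_w(t)^{-1})$.
\end{lem}

\begin{proof}
Let $p$ be the characteristic. For $f\in t\FF_p[t]$ put
$$u(f)=\begin{pmatrix}1&f\\0&1\end{pmatrix},\qquad v(f)=\begin{pmatrix}1&0\\f&1\end{pmatrix}.$$
If $k\ge1$ and all $f_i,g_i\in t\FF_p[t]$ are nonzero, then the upper left entry of $u(f_1)v(g_1)\cdots u(f_k)v(g_k)$ has degree $\sum_i\deg f_ig_i$ and the other entries have smaller degree. So the trace of this product is not constant. In particular, the groups $U=\{u(f)\}$ and $V=\{v(f)\}$ generate their free product.

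The kernel of $U*V\to U\times V$ is free on the nontrivial commutators $[u(f),v(g)]$, and each of its nontrivial elements is conjugate to a product of the above form. Put $x_i(t)=[u(t^i),v(t)]$ for $1\le i\le d$. Then for $w\in W$ the polynomial $f_w(t)=\tr w(x(t))$ is not constant, and its degree is at most some $D$ independent of $p$.

Let $L$ be the splitting field over $\FF_Q(t)$ of the polynomials $Y^2-f_wY+1$, $w\in W$. By Hensel's lemma they split over $\FF_Q((1/t))$, so the constant field of $L$ is $\FF_Q$. We have $[L:\FF_Q(t)]\le2^{|W|}$, and the genus of $L$ is bounded by Castelnuovo's inequality. By Weil's theorem, $L$ has $Q+O(Q^{1/2})$ rational places. Hence for at least $2^{-|W|}Q-O(Q^{1/2})$ values $t\in\FF_Q$, each $Y^2-f_w(t)Y+1$ has a root $\alpha_w(t)\in\FF_Q$. Let $X_Q$ consist of these values, except for the boundedly many at which some $f_w$ equals $\pm2$. As $\alpha_w(t)$ determines $f_w(t)$, the fibres of $\alpha_w$ have size at most $D$.
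\end{proof}

Put $e=q^2-1$. We call $A\in\GL_m(q)$, with eigenvalues $\alpha_1,\ldots,\alpha_m$, \emph{generic} if the $2m$ elements $\alpha_i^{e}$, $\alpha_i^{-e}$ are pairwise distinct. Such a matrix has no eigenvalue in $\FF_{q^2}$. We find generic word values in extension field subgroups, following the method of \cite[\S2]{LS}.

\begin{lem}\label{generic}
Let $m=m_1+m_2$ be sufficiently large, with $|m_1-m_2|\le1$. For every prime power $q$ there is a tuple $x\in(\SL_{m_1}(q)\times\SL_{m_2}(q))^d$ such that $w(x)\in\SL_m(q)$ is generic for all $w\in W$.
\end{lem}

\begin{proof}
Let $j\in\{3,4\}$. By Borel's theorem \cite{Bo}, the morphism $w\colon\SL_j^d\to\SL_j$ is dominant in every characteristic. The points at which its fibre has dimension greater than $(d-1)\dim\SL_j$ therefore form a closed subscheme of $\SL_j^d$ over $\mathbb Z$ which is a proper subvariety in every characteristic. The Lang--Weil upper bound now gives, for every $Q$ and every $Y\subseteq\SL_j(Q)$,
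\begin{equation}\label{borel}
\Pr_{x\in\SL_j(Q)^d}[w(x)\in Y]=O\Bigl(\frac1Q+\frac{|Y|}{|\SL_j(Q)|}\Bigr),
\end{equation}
cf.\ the proof of \cite[Proposition 2.1]{LS}.

Write each $m_i$ as $3k+4k'$ with $k,k'\ge m/20$. Then $\SL_{m_1}(q)\times\SL_{m_2}(q)$ contains a block diagonal product of four groups $\SL_j(Q)\le\SL_{jk}(q)$, where $Q=q^k$ and $k\ge m/20$. We choose the components of $x$ in these groups one after another. At a given step and for a given $w$, let $E$ be the set of all $\alpha^{\pm e}$, where $\alpha$ is an eigenvalue of $w(x)$ on a block already chosen. It has at most $2m$ elements and is stable under inversion and $q$th powers. Call $y\in\SL_j(Q)$ \emph{bad} if its image in $\SL_{jk}(q)$ is not generic or has an eigenvalue $\alpha$ with $\alpha^e\in E$. We claim that the proportion of bad elements is $O(mq^2Q^{-1/2})$. This tends to $0$ as $m\to\infty$, uniformly in $q$, so the lemma will follow from (\ref{borel}) and a union bound over $W$.

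Each monic $P\in\FF_Q[t]$ of degree $j$ with constant term $(-1)^j$ is the characteristic polynomial of a proportion $O(Q^{1-j})$ of $\SL_j(Q)$. So it suffices to show that only $O(meQ^{j-3/2})$ such polynomials come from bad elements. An irreducible factor of $P$ of degree $\delta$, with root $\alpha$, contributes the eigenvalues $\alpha^{q^i}$, $0\le i<k\delta$, over $\FF_q$. Thus a bad element falls under one of three cases.

\smallskip
(a) \emph{Some root $\alpha$ of $P$ has $\alpha^e\in E$.} There are at most $2me$ such $\alpha$, and each is a root of at most $Q^{j-2}$ polynomials $P$.

\smallskip
(b) \emph{$P=ff'g$, where $f,f'$ are irreducible with roots $\alpha,\beta$ such that $\beta^e=\alpha^{\pm eq^i}$ for some $i$.} We may assume $\deg f\le\deg f'$. Given $f$, there are $O(ke)$ choices of $f'$. The number of choices of $f$ and $g$ is at most $Q^{\deg f+\deg g-1}\le Q^{j-2}$ if $\deg g>0$, and at most $Q^{j/2}\le Q^{j-3/2}$ if $g=1$.

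\smallskip
(c) \emph{$P$ has a root $\alpha$ of degree $\delta$ such that $\gamma=\alpha^e$ satisfies $\gamma^2=1$, or $\gamma^{q^i}=\gamma^{\pm1}$ with $0<i<k\delta$.} In the latter case $\gamma^{q^h}=\gamma^{\pm1}$ for $h=\gcd(i,k\delta)\le k\delta/2$. So there are $O(keQ^{\delta/2})$ choices of $\alpha$. Each is a root of at most $Q^{\max(j-\delta-1,0)}$ polynomials $P$, and $\delta/2+\max(j-\delta-1,0)\le j-3/2$.
\end{proof}

\section{Products of Two Classes of Matrices}

In this section $K$ is any finite field, and $\sim$ denotes similarity. If $A\in\SL_m(K)$ has $m$ distinct eigenvalues, then the determinant maps its centralizer in $\GL_m(K)$ onto $K^\times$, so its $\SL_m(K)$-class is its whole similarity class. Our aim is the following result. Closely related factorization theorems are due to Sourour \cite{So}, Lev \cite{Le}, and B\"unger and Nielsen \cite{BN}. We give a full proof, since the smallest fields matter most to us.

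\begin{prop}\label{linear}
Let $m\ge20$, $m_1=\lfloor m/2\rfloor$ and $m_2=m-m_1$. Let $A=A_1\oplus A_2$ and $B=B_1\oplus B_2$ with $A_i,B_i\in\SL_{m_i}(K)$. Suppose that each of $A$ and $B$ has $m$ distinct eigenvalues and that
\begin{equation}\label{unmatched}
A_i\not\sim\lambda B_i^{-1}\qquad\text{for } i=1,2\text{ and all }\lambda\in K^\times.
\end{equation}
Then every non-scalar element of $\SL_m(K)$ is the product of a conjugate of $A$ and a conjugate of $B$.
\end{prop}

A \emph{pseudo-reflection} is an invertible matrix $\rho$ with $\rank(\rho-1)=1$. It is determined up to similarity by its size and determinant. We call a non-scalar invertible matrix \emph{admissible} if it is semisimple or a scalar multiple of a pseudo-reflection.

\begin{lem}\label{gow}
Let $k\ge10$ and let $A,B\in H=\SL_k(K)$ each have $k$ distinct eigenvalues, with $A\not\sim\lambda B^{-1}$ for all $\lambda\in K^\times$. Then $A^HB^H$ contains every admissible $c\in H$.
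\end{lem}

\begin{proof}
For semisimple $c$ we recall Gow's argument \cite{Go}. Put $\omega_\chi=|c^H|\chi(c^{-1})/\chi(1)$. By the Frobenius formula we must show that
$$\sum_{\chi\in\Irr(H)}\chi(A)\chi(B)\omega_\chi\ne0.$$
We reduce modulo a prime above the characteristic $p$ of $K$. Every $\chi$ other than the Steinberg character $\St$ lies in a $p$-block of maximal defect \cite{Hu}. As $p$ divides $|c^H|$, we have $\omega_\chi\equiv0$ for these $\chi$. On the other hand, $\St(s)=\pm|C_H(s)|_p$ for semisimple $s$. So $\St(A)\St(B)=\pm1$ and $\omega_\St$ is prime to $p$, and the sum is nonzero.

For $c=\lambda\rho$ with $\rho$ a pseudo-reflection we use Levelt's construction, see \cite{BH}. The companion matrices $C_1\sim A$ and $C_2\sim\lambda B^{-1}$ are distinct and differ only in the last column. Hence $C_1C_2^{-1}$ is a pseudo-reflection of determinant $\lambda^{-k}=\det\rho$. Thus $c\sim C_1\cdot\lambda C_2^{-1}$, and $\lambda C_2^{-1}\sim B$.
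\end{proof}

For invertible matrices $g,c,c'$, write $g\to(c,c')$ if $g$ is similar to a matrix
$$\begin{pmatrix}1&0\\ *&1\end{pmatrix}\begin{pmatrix}c&0\\0&c'\end{pmatrix}\begin{pmatrix}1&*\\0&1\end{pmatrix},$$
that is, to a matrix with upper left block $c$ and Schur complement $c'$. This relation depends only on the three similarity classes. It is compatible with scalar multiples and with direct sums, where we allow $c$ or $c'$ to be empty.

\begin{lem}\label{cyclic}
Let $0<k<n$, and let $g\in\GL_n(K)$, $c\in\GL_k(K)$, $c'\in\GL_{n-k}(K)$ be cyclic matrices with $\det g=\det c\det c'$. Then $g\to(c,c')$.
\end{lem}

\begin{proof}
Take $c$ and $c'$ in companion form, with ones on the subdiagonal, and let $P,P'$ be their characteristic polynomials. Let $E=e_1e_k^\tp$, of size $(n-k)\times k$. For any $Z$ of size $k\times(n-k)$, the matrix
$$N=\begin{pmatrix}c&cZ\\E&c'+EZ\end{pmatrix}$$
satisfies $N\to(c,c')$. It is a Hessenberg matrix with ones on the subdiagonal, so it is cyclic. As $E$ has rank one,
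\begin{align*}
\det(t-N)&=P(t)\det\bigl(t-c'-tE(t-c)^{-1}Z\bigr)\\
&=P(t)P'(t)-t\cdot e_k^\tp\adj(t-c)\,Z\,\adj(t-c')e_1.
\end{align*}
The covector $e_k^\tp$ is cyclic for $c$, so the entries of $e_k^\tp\adj(t-c)$ form a basis of the polynomials of degree less than $k$. Likewise the entries of $\adj(t-c')e_1$ form a basis of the polynomials of degree less than $n-k$. Their products span the polynomials of degree at most $n-2$. Hence $\det(t-N)$ can be any monic polynomial of degree $n$ with constant term $P(0)P'(0)$, and we can arrange that $N\sim g$.
\end{proof}

\begin{lem}\label{cut}
Let $m,m_1,m_2$ be as in Proposition \ref{linear}. For every non-scalar $g\in\SL_m(K)$ there are admissible $c\in\SL_{m_1}(K)$ and $c'\in\SL_{m_2}(K)$ with $g\to(c,c')$.
\end{lem}

\begin{proof}
Decompose $g\sim g_1\oplus\cdots\oplus g_r\oplus\lambda I_u$ according to its invariant factors, where the $g_i$ are cyclic of sizes $n_1\ge\cdots\ge n_r\ge2$ and $r\ge1$. If $u>0$, then $\lambda$ is an eigenvalue of each $g_i$. Recall that $\GL_k(K)$ contains an irreducible matrix of any prescribed determinant. By Lemma \ref{cyclic} we can therefore cut $g_i$ at any position $0<k_i<n_i$ into two irreducible pieces, the first with any determinant. The scalar block can be divided in any way. It is enough to arrange that $\det c=1$.

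\smallskip
(a) Suppose that $\sum_i(n_i-2)\ge2$. Then $m_1,m_2\ge r+1$. So we can make the cuts in such a way that the two sides have sizes $m_1$ and $m_2$, and each side receives an irreducible piece of size at least $2$. Both $c$ and $c'$ are then semisimple and non-scalar, and one piece adjusts $\det c$.

\smallskip
(b) Suppose that two of the $n_i$ equal $2$. The two blocks have the same characteristic polynomial $t^2-\tau t+\delta$. For any irreducible $\alpha\in\GL_2(K)$, their sum is similar to
$$\begin{pmatrix}1&0\\-\alpha&1\end{pmatrix}\begin{pmatrix}0&1\\-\delta&\tau\end{pmatrix}\begin{pmatrix}1&0\\ \alpha&1\end{pmatrix}
=\begin{pmatrix}\alpha&1\\ \tau\alpha-\alpha^2-\delta&\tau-\alpha\end{pmatrix}\to(\alpha,\delta\alpha^{-1}).$$
As $m_1,m_2\ge r$, the other blocks can be cut so that the sizes are correct. Again $c$ and $c'$ are semisimple and non-scalar, and $\alpha$ adjusts $\det c$.

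\smallskip
In the remaining cases $(n_i)$ is $(2)$, $(3)$ or $(3,2)$, and $u\ge m-5$. We replace $g$ by $\lambda^{-1}g$ and look for admissible $c,c'$ of determinants $\delta_1=\lambda^{-m_1}$ and $\delta_2=\lambda^{-m_2}$. Write $K^m=V_1\oplus V_2$ with $\dim V_i=m_i$. Fix nonzero linear forms $\varphi_i$ on $V_i$, extended by zero on the other summand.

\smallskip
(c) In case $(2)$, $g$ is a pseudo-reflection of determinant $\delta_1\delta_2$. Choose nonzero $\xi_i\in V_i$ with $\varphi_1(\xi_1)=\delta_1-1$ and $\varphi_2(\xi_2)=\delta_1(\delta_2-1)$. Then
$$g\sim1+(\xi_1+\xi_2)(\varphi_1+\varphi_2)\to(1+\xi_1\varphi_1,\ 1+\delta_1^{-1}\xi_2\varphi_2).$$

\smallskip
(d) In case $(3)$, $g-1$ has rank $2$. The similarity class of $g$ is determined by that of the cyclic transformation $\gamma$ which it induces on $K^m/\ker(g-1)$. By Lemma \ref{cyclic},
$$\gamma\sim\begin{pmatrix}\delta_1&0\\ \beta&1\end{pmatrix}\begin{pmatrix}1&\beta'\\0&\delta_2\end{pmatrix}$$
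for some $\beta,\beta'\in K$. Choose linearly independent $\xi_1,\xi_2\in K^m$ such that $\xi_i$ has a nonzero component in $V_i$ and
$$\varphi_i(\xi_i)=\delta_i-1,\qquad\varphi_2(\xi_1)=\beta,\qquad\varphi_1(\xi_2)=\beta'.$$
Put $\rho_i=1+\xi_i\varphi_i$. Then $\rho_1\rho_2-1$ has kernel $\ker\varphi_1\cap\ker\varphi_2$, and $\rho_1\rho_2$ acts on the quotient by the displayed product. So $g\sim\rho_1\rho_2$. Now $\rho_1$ is block lower triangular with diagonal $(c,1)$, and $\rho_2$ is block upper triangular with diagonal $(1,c')$, where $c,c'$ are pseudo-reflections of determinants $\delta_1,\delta_2$. Hence $g\to(c,c')$.

\smallskip
(e) In case $(3,2)$, we use $g_1\to(\nu,\alpha)$, with $\nu\in K^\times$ at our disposal and $\alpha\in\GL_2(K)$ irreducible. We shall have $c'=\alpha\oplus I$. The block $g_2$ has eigenvalue $1$, so it is semisimple or a transvection. If it is semisimple, take $c=g_2\oplus\nu\oplus I$ with $\nu=\delta_1/\det g_2$. If it is a transvection and $\delta_1=1$, take $\nu=1$ and $c=g_2\oplus I$. If it is a transvection and $\delta_1\ne1$, use $g_2\to(1,1)$ and take $\nu=\delta_1$ and $c=\nu\oplus I$.
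\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By Lemma \ref{cut}, a non-scalar $g$ is similar to $v^-(c\oplus c')v^+$, with $v^\pm$ block unitriangular and $c,c'$ admissible of determinant $1$. By Lemma \ref{gow}, $c\oplus c'=A'B'$ for block diagonal matrices $A'\sim A$ and $B'\sim B$. The matrices $v^-A'$ and $B'v^+$ have the same squarefree characteristic polynomials as $A$ and $B$ respectively, so they are similar to $A$ and $B$.
\end{proof}

\section{Simple Groups of Lie Type}\label{lie}

In this section we prove Theorem \ref{main} for groups of Lie type, beginning with those of bounded rank.

\begin{prop}\label{suzuki}
Theorem \ref{main} holds for the Suzuki and Ree groups.
\end{prop}

\begin{proof}
Write $G=\cG^F$, where $\cG$ is one of three fixed simply connected algebraic groups. By \cite{Bo}, the tuples $x\in\cG^d$ for which some $w(x)$, $w\in W$, is not regular semisimple form a proper closed subvariety. A fixed proper subvariety of $\cG^d$ does not contain $G^d$ once $G$ is large \cite[\S\S3--4]{LP}. So we can choose $x\in G^d$ with all $w(x)$ regular semisimple. These elements are real in $\cG$, because the Weyl group contains $-1$. Their centralizers are connected, so they are real in $G$.

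By Lemma 3.4 and the proof of Proposition 3.5 of \cite{LT1}, the values $|\chi(s)|$ are bounded for $\chi\in\Irr(G)$ and regular semisimple $s$, and $\sum_{\chi\ne1_G}|\chi(g)|/\chi(1)\to0$ as $|G|\to\infty$, uniformly in $g\neq1$. By the Frobenius formula, the product of any two regular semisimple classes then contains $G\setminus\{1\}$.
\end{proof}

For the other groups we use the Gauss decomposition with prescribed semisimple part, see \cite{EG} and \cite{CEG}. It holds with no lower bound on the size of the field.

\begin{thm}[Ellers--Gordeev]\label{gauss}
Let $\cG$ be a simple, simply connected algebraic group over $\FF_q$ with Frobenius map $F$, such that $\cG^F$ is quasisimple. Let $\cT$ be the intersection of two opposite $F$-stable Borel subgroups, and let $U^\pm$ be the groups of $F$-fixed points of their unipotent radicals. For every $h\in\cT^F$, every non-central element of $\cG^F$ is conjugate to an element of $U^-hU^+$.
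\end{thm}

As in \cite{EG}, we combine this with an elementary observation. If $s$ normalizes a finite group $R$, then
\begin{equation}\label{fpf}
C_R(s)=1\quad\Longrightarrow\quad Rs=sR=s^R,
\end{equation}
since $s^R$ is contained in $Rs$ and has $|R|$ elements.

\begin{prop}\label{bounded}
Theorem \ref{main} holds for simple groups of Lie type of bounded rank.
\end{prop}

\begin{proof}
By Proposition \ref{suzuki} we may work in a group $\cG^F$ as in Theorem \ref{gauss}, with $q$ large. Let $\mathcal B$ be Kostant's cascade \cite{Ko}: take the highest root, then the highest roots of the components of the subsystem orthogonal to it, and so on until no roots remain. The set $\mathcal B$ is strongly orthogonal, it is stable under the diagram automorphism $\sigma$ induced by $F$, and no root is orthogonal to all of it.

The subgroups $\SL_2$ attached to the roots in $\mathcal B$ therefore commute and are permuted by $F$. An orbit $\{\beta,\ldots,\sigma^{k-1}\beta\}$, where $k\le3$, gives a homomorphism $\SL_2(q^k)\to\cG^F$ with
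$$\diag(\alpha,\alpha^{-1})\mapsto\prod_{i=0}^{k-1}(\sigma^i\beta)^\vee(\alpha^{q^i})\in\cT^F.$$
For each orbit choose $t\in X_{q^k}$ as in Lemma \ref{sl2}, uniformly and independently, and let $x$ be the product of the images of the tuples $x(t)$. Each $w(x)$ is real and conjugate to an element $s_w\in\cT^F$, the product of the images of the diagonal matrices in that lemma.

Given a root $\gamma$, choose an orbit not orthogonal to it. This orbit contributes to $\gamma(s_w)$ the factor $\alpha_w(t)^n$, where $n=\sum_i\langle\gamma,(\sigma^i\beta)^\vee\rangle q^i$. The coefficients lie in $[-3,3]$ and are not all zero, so $0<|n|\le9q^{k-1}$ for $q\ge4$. Hence $\gamma(s_w)=1$ with probability at most $9D/\kappa q$. For large $q$ we can thus arrange that $\gamma(s_w)\ne1$ for all $\gamma$ and $w$, so that $C_{U^\pm}(s_w)=1$. By Theorem \ref{gauss}, every non-central element is conjugate to an element of $(U^-s_w)(s_{w'}U^+)$, and (\ref{fpf}) completes the proof.
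\end{proof}

\begin{prop}\label{typeA}
Theorem \ref{main} holds for $\PSL_n(q)$, for all sufficiently large $n$ and all $q$.
\end{prop}

\begin{proof}
Let $m=\lfloor n/2\rfloor$, and embed $\SL_m(q)$ in $\SL_n(q)$ by $A\mapsto A\oplus A^{-\tp}\oplus I_{n-2m}$. Take the image of a tuple $x$ given by Lemma \ref{generic}, and let $A=w(x)$, $B=w'(x)$. Their images have $n$ distinct eigenvalues and are real.

Replacing $B$ by $B^{-\tp}$ does not change the class of its image. As $B$ is generic, it is not similar to a scalar multiple of $B^{-1}$. So after this replacement, if necessary, $A\not\sim\lambda B^{-1}$ for all $\lambda\in\FF_q^\times$. The same then holds for the second blocks $A^{-\tp}\oplus I_{n-2m}$ and $B^{-\tp}\oplus I_{n-2m}$, since $A$ and $B$ have no eigenvalue in $\FF_q$. Now apply Proposition \ref{linear}.
\end{proof}

It remains to treat $G=\Sp(V)$, $\SU(V)$ and $\Omega(V)$ in large dimension, where $q$ is odd if $V$ is orthogonal of odd dimension. Let $K$ be the field of scalars of $V$, so $K=\FF_{q^2}$ in the unitary case and $K=\FF_q$ otherwise. Write
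$$V=M\oplus V_0\oplus M',$$
where $M$ and $M'$ are totally singular of dimension $m$, equipped with dual bases, and $V_0=(M\oplus M')^\perp$ is anisotropic. Thus $\dim V_0\le2$.

For $A\in\GL_m(K)$, let $\iota(A)$ be the isometry which acts as $A$ on $M$, fixes $V_0$ pointwise and preserves $M'$. Then $\iota(\SL_m(K))\le G$. Let $R^+$ and $R^-$ be the unipotent radicals of the stabilizers of $M$ and $M'$.

\begin{lem}\label{levi}
If $m\ge20$, every non-central $g\in G$ is conjugate to an element of $R^-\iota(l)R^+$ for some non-scalar $l\in\SL_m(K)$.
\end{lem}

\begin{proof}
Let $U_m^\pm$ be the unitriangular subgroups of $\SL_m(K)$. We apply Theorem \ref{gauss}, through the spin cover in the orthogonal case, with
$$U^-=R^-\iota(U_m^-),\qquad U^+=\iota(U_m^+)R^+,\qquad h=\iota(h_0),$$
where $h_0\in\SL_m(K)$ is diagonal. We may then assume that $g=v^-\iota(l)v^+$ with $v^\pm\in R^\pm$ and $l\in U_m^-h_0U_m^+$. If $|K|>2$, choose $h_0$ non-scalar. Then $l$ is non-scalar too.

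Suppose that $K=\FF_2$ and $l=1$. We may assume that $v^+\ne1$. Indeed, the roles of $M$ and $M'$ can be exchanged, because every element of $R^+\iota(l')R^-$ is conjugate to an element of $R^-R^+\iota(l')=R^-\iota(l')R^+$. Write $v^+$ in block form, and for an alternating matrix $Y$ define $v\in R^-$, as follows:
$$v^+=\begin{pmatrix}1&P&X\\0&1&P'\\0&0&1\end{pmatrix},\qquad v=\begin{pmatrix}1&0&0\\0&1&0\\Y&0&1\end{pmatrix}.$$
If $X=0$, then $P'=0$ because $v^+M'$ is totally singular and $V_0$ is anisotropic, and it follows that $v^+=1$. So there is a vector $\xi$ with $X\xi\ne0$. By the Chevalley--Warning theorem there is a nonzero $\eta$, in a hyperplane not containing $\xi$, with
$$\xi^\tp X\eta=\eta^\tp X\xi=\eta^\tp X\eta=0,\qquad P'\eta=0,\qquad\eta^\tp P=0.$$
Take $Y=\xi\eta^\tp+\eta\xi^\tp$. Then $XY\ne0$, as $\xi$ and $\eta$ are independent. The image of $XY$ lies in $\langle X\xi,X\eta\rangle$, and $XY$ maps $X\xi$ into $\langle X\eta\rangle$ and kills $X\eta$. So $l'=1+XY$ is a nontrivial unipotent matrix.

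The upper left block of $v^+v$ is $l'$, which is invertible. Hence $v^+v$ lies in $R^-yR^+$ for an isometry $y$ which preserves $M$, $V_0$ and $M'$. It acts on $M$ as $l'$, and on $V_0$ as the Schur complement $1-P'Y(l')^{-1}P$. Now $P'Y=(P'\xi)\eta^\tp$ and $\eta^\tp l'=\eta^\tp$, so this complement is $1-(P'\xi)\eta^\tp P=1$. Therefore $v^{-1}gv\in R^-\iota(l')R^+$.
\end{proof}

\begin{prop}\label{classical}
Theorem \ref{main} holds for the simple symplectic, unitary and orthogonal groups of sufficiently large rank, for all $q$.
\end{prop}

\begin{proof}
Let $m_1=\lfloor m/2\rfloor$ and $m_2=m-m_1$. Choose $x\in(\SL_{m_1}(q)\times\SL_{m_2}(q))^d$ by Lemma \ref{generic}, with one exception: if $G=\Omega^+_{2m}(q)$, apply the lemma to $m_1$ and $m_2-1$ and append a trivial block of size $1$. We show that $\iota(x)$ is as required. Let $A=A_1\oplus A_2=w(x)$ and $s=\iota(A)$, where $w\in W$. Note that $A$ has $m$ distinct eigenvalues.

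\smallskip
(a) \emph{We have $C_{R^\pm}(s)=1$.} Since $A$ has entries in $\FF_q$, the element $s$ acts on $M'$ as $A^{-\tp}$ in all cases. If $G\ne\Omega^+_{2m}(q)$, its spectra on $M$, $V_0$ and $M'$ are pairwise disjoint, which gives the claim. If $G=\Omega_{2m}^+(q)$, then $R^+$ and $R^-$ are the modules $\wedge^2M$ and $\wedge^2M'$, on which $s$ has no eigenvalue $1$.

\smallskip
(b) \emph{The class $s^G$ is invariant under the full isometry group $I$ of $V$.} We must show that $C_I(s)$ maps onto $I/G$. For symplectic groups $I=G$. In general $C_I(s)$ contains $\iota(c)$ for every $c\in\GL_m(K)$ commuting with $A$, and $\det c$ is arbitrary. In the unitary case $\iota(c)$ has determinant $(\det c)^{1-q}$, which suffices. In the orthogonal case $s$ fixes a non-singular vector, in $V_0$ or in the appended hyperbolic plane, and so it commutes with a reflection. For even $q$ this suffices. For odd $q$ we use in addition that $\iota(c)$ has spinor norm $\det c$.

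Exchanging the basis vectors of $M$ in the $i$th block with their duals, with signs if necessary, is an isometry. So (b) shows that $s^G$ does not change when either $A_i$ is replaced by $A_i^{-\tp}$. As $A^{-\tp}\sim A^{-1}$, it also shows that $s$ is real.

\smallskip
(c) Now let $B=B_1\oplus B_2=w'(x)$, where $w'\in W$. By genericity, $B_i\not\sim\lambda B_i^{-1}$ for all $\lambda\in K^\times$, since $\lambda^e=1$. So $A_i$ cannot be similar both to a scalar multiple of $B_i$ and to a scalar multiple of $B_i^{-1}$. Replacing $B_i$ by $B_i^{-\tp}$ where necessary, we obtain (\ref{unmatched}) without changing $\iota(B)^G$.

Let $g\in G$ be non-central. By Lemma \ref{levi} it is conjugate to $v^-\iota(l)v^+$, with $v^\pm\in R^\pm$ and $l$ non-scalar. By Proposition \ref{linear}, $l=A'B'$, where $A'$ and $B'$ are conjugate in $\SL_m(K)$ to $A$ and $B$. By (a) and (\ref{fpf}),
$$v^-\iota(l)v^+=\bigl(v^-\iota(A')\bigr)\bigl(\iota(B')v^+\bigr)\in\iota(A)^G\,\iota(B)^G.$$
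Passing to $G/Z(G)$ gives the result.
\end{proof}

\section{Alternating Groups}

We use the following theorem of Larsen and Shalev \cite[Theorem 1.1]{LS}: if $n$ is sufficiently large and $\sigma\in\SN$ has at most $n^{1/128}$ cycles, fixed points included, then $(\sigma^{\SN})^2=\AN$. Our task is to find one tuple at which all words in $W$ have the same cycle type, with few cycles.

\begin{prop}\label{alternating}
Theorem \ref{main} holds for the alternating groups.
\end{prop}

\begin{proof}
Let $\ell$ be a prime and $Q=2^\ell$. Every prime divisor of $Q-1$ exceeds $\ell$, so there are at most $\ell/\log_2\ell$ of them. Hence at most $Q/\log_2\ell$ elements of $\FF_Q^\times$ are not generators. By Lemma \ref{sl2}, for large $\ell$ there is $t\in X_Q$ such that $\alpha_w(t)$ is a generator for every $w\in W$. Then each $w(x(t))$ acts on the projective line with cycle type $(Q-1,1,1)$. The simple group $\SL_2(Q)$ acts by even permutations.

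Let $\ell_0<\ell_1<\cdots$ be the consecutive primes from some point on. We take $\ell_0$ so large that the above applies to each $\ell_i$ and that $\ell_{i+1}-\ell_i\le\ell_i/200$. The greedy algorithm gives
$$n=\sum_ic_i(2^{\ell_i}+1)+n',\qquad0\le c_i\le2^{\ell_{i+1}-\ell_i},\qquad0\le n'\le2^{\ell_0}.$$
At most $\log_2n$ of the $c_i$ are nonzero, and each is at most $n^{1/200}$. Define $x\in\AN^d$ by using $c_i$ copies of the action on $2^{\ell_i}+1$ points for each $i$, together with $n'$ fixed points. All the $w(x)$ lie in one class $C$ of $\SN$, and their number of cycles is at most
$$3n^{1/200}\log_2n+2^{\ell_0}\le n^{1/128}$$
for large $n$. So $C^2=\AN$. The elements of $C$ have at least two fixed points, so $C$ is a single real class of $\AN$.
\end{proof}

By the classification of finite simple groups, Propositions \ref{bounded}, \ref{typeA}, \ref{classical} and \ref{alternating} prove Theorem \ref{main}, and with it Theorem \ref{one}.

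\section{Surjective Words and Thin Bases}

\begin{proof}[Proof of Corollary \ref{quadratic}]
If $z$ occurs once, then $w=g$ can be solved for $z$ in any group. Suppose it occurs twice. After a cyclic permutation, and possibly replacing $z$ by $z^{-1}$, we have $w=azbz^{\pm1}$ with $a$ and $b$ words in the other letters.

If $w=azbz^{-1}$, then $a,b\ne1$ because $w$ is cyclically reduced. Choose $x$ by Theorem \ref{main} for $W=\{a,b\}$. The set $w(G)$ is normal and contains $a(x)\,b(x)^G$, so it contains $a(x)^Gb(x)^G\supseteq G\setminus\{1\}$.

If $w=azbz=ab^{-1}(bz)^2$, then $ab^{-1}\ne1$ because $w$ is not a square. Here $w(G)$ is the product of $(ab^{-1})(G)$ and the set of all squares, and we apply Theorem \ref{main} to $W=\{ab^{-1},z^2\}$. In both cases $1$ is also a value of $w$.
\end{proof}

Finally we return to thin bases. This step does use character estimates.

\begin{prop}\label{thin}
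Let $w$ be a nontrivial word and $G$ a simple classical group of sufficiently large rank. There are a conjugacy class $C\subseteq w(G)$ and a subset $X\subseteq C$ with $X^2=G$ and $|X|=O(|G|^{1/2}\log^{1/2}|G|)$.
\end{prop}

\begin{proof}
Let $r$ be the rank and let $C=s^G$ be the class constructed in \S\ref{lie}. Then $C^2=G$ and $|C_G(s)|\le q^{O(r)}$. We use three known estimates, all uniform in $q$.
\begin{enumerate}
\item[(i)] For each $\epsilon>0$ there is $\delta>0$ such that $|C_G(s)|\le|G|^\delta$ implies $|\chi(s)|=O(\chi(1)^\epsilon)$ for all $\chi\in\Irr(G)$ \cite[Theorem 1.3]{GLT}.
\item[(ii)] There is an absolute constant $c>0$ such that $|g^G|\ge|G|^{1/4}$ implies $|\chi(g)|\le\chi(1)^{1-c}$ \cite[Theorem A]{LT2}.
\item[(iii)] For each $\epsilon>0$, $\sum_{\chi\ne1_G}\chi(1)^{-\epsilon}\to0$ as $r\to\infty$ \cite{LiS}.
\end{enumerate}
Take $\epsilon=c/3$. By the Frobenius formula, for large $r$ every element of $Z=\{g:|g^G|\ge|G|^{1/4}\}$ has at least $|C|^2/(2|G|)$ representations as a product of two elements of $C$. By the sampling result \cite[Proposition 2.3]{LT1}, this gives subsets $X_0,Y_0\subseteq C$ of size $O(|G|^{1/2}\log^{1/2}|G|)$ with $X_0Y_0\supseteq Z$.

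The group $G$ has $O(q^r)$ classes \cite{FG}, so $|G\setminus Z|\le|G|^{1/2}$. For each $g\notin Z$ choose two elements of $C$ with product $g$, and let $X$ consist of these elements together with $X_0\cup Y_0$.
\end{proof}

\begin{thebibliography}{LWZ}

\bibitem[BGK]{BGK} T. Bandman, S. Garion and B. Kunyavski\u{\i}, Equations in simple matrix groups: algebra, geometry, arithmetic, dynamics, arXiv:1302.4667.

\bibitem[BH]{BH} F. Beukers and G. Heckman, Monodromy for the hypergeometric function ${}_nF_{n-1}$, \emph{Invent. Math.} \textbf{95} (1989).

\bibitem[Bo]{Bo} A. Borel, On free subgroups of semi-simple groups, \emph{Enseign. Math.} \textbf{29} (1983).

\bibitem[BN]{BN} F. B\"unger and K. Nielsen, A matrix-decomposition theorem for $\GL_n(K)$, \emph{Linear Algebra Appl.} \textbf{298} (1999).

\bibitem[CEG]{CEG} V. Chernousov, E. W. Ellers and N. Gordeev, Gauss decomposition with prescribed semisimple part: short proof, \emph{J. Algebra} \textbf{229} (2000).

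\bibitem[EG]{EG} E. W. Ellers and N. Gordeev, On the conjectures of J. Thompson and O. Ore, \emph{Trans. Amer. Math. Soc.} \textbf{350} (1998).

\bibitem[FG]{FG} J. Fulman and R. Guralnick, Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements, \emph{Trans. Amer. Math. Soc.} \textbf{364} (2012).

\bibitem[Go]{Go} R. Gow, Commutators in finite simple groups of Lie type, \emph{Bull. London Math. Soc.} \textbf{32} (2000).

\bibitem[GLT]{GLT} R. Guralnick, M. Larsen and P. H. Tiep, Character levels and character bounds for finite classical groups, \emph{Invent. Math.} \textbf{235} (2024).

\bibitem[GM]{GM} R. Guralnick and G. Malle, Products of conjugacy classes and fixed point spaces, \emph{J. Amer. Math. Soc.} \textbf{25} (2012).

\bibitem[HLS]{HLS} C. Y. Hui, M. Larsen and A. Shalev, The Waring problem for Lie groups and Chevalley groups, arXiv:1404.4786.

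\bibitem[Hu]{Hu} J. E. Humphreys, Defect groups for finite groups of Lie type, \emph{Math. Z.} \textbf{119} (1971).

\bibitem[JLO]{JLO} S. Jambor, M. W. Liebeck and E. A. O'Brien, Some word maps that are non-surjective on infinitely many finite simple groups, arXiv:1205.1952.

\bibitem[Ko]{Ko} B. Kostant, The cascade of orthogonal roots and the coadjoint structure of the nilradical of a Borel subgroup of a semisimple Lie group, \emph{Mosc. Math. J.} \textbf{12} (2012).

\bibitem[LP]{LP} M. Larsen and R. Pink, Finite subgroups of algebraic groups, \emph{J. Amer. Math. Soc.} \textbf{24} (2011).

\bibitem[LS]{LS} M. Larsen and A. Shalev, Word maps and Waring type problems, \emph{J. Amer. Math. Soc.} \textbf{22} (2009).

\bibitem[LST]{LST} M. Larsen, A. Shalev and P. H. Tiep, The Waring problem for finite simple groups, \emph{Ann. of Math.} \textbf{174} (2011).

\bibitem[LT1]{LT1} M. Larsen and P. H. Tiep, A refined Waring problem for finite simple groups, arXiv:1312.4998.

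\bibitem[LT2]{LT2} M. Larsen and P. H. Tiep, Uniform character bounds for finite classical groups, \emph{Ann. of Math.} \textbf{200} (2024).

\bibitem[LT3]{LT3} M. Larsen and P. H. Tiep, Character estimates for finite classical groups and the asymptotic Thompson conjecture, arXiv:2403.09047.

\bibitem[Le]{Le} A. Lev, Products of cyclic conjugacy classes in the groups $\PSL(n,F)$, \emph{Linear Algebra Appl.} \textbf{179} (1993).

\bibitem[LWZ]{LWZ} J. Liao, L. Wang and J. Zhang, Thompson's conjecture for finite simple groups of Lie type over small fields, arXiv:2608.17891.

\bibitem[LiS]{LiS} M. W. Liebeck and A. Shalev, Character degrees and random walks in finite groups of Lie type, \emph{Proc. London Math. Soc.} \textbf{90} (2005).

\bibitem[Sh]{Sh} O. Sheinfeld, On Shalev's quantitative version of Thompson's conjecture, arXiv:2609.22004.

\bibitem[So]{So} A. R. Sourour, A factorization theorem for matrices, \emph{Linear Multilinear Algebra} \textbf{19} (1986).

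\end{thebibliography}

\end{document}
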